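\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\PP}{\mathbb P}
\newcommand{\fg}{\mathfrak g}\newcommand{\fh}{\mathfrak h}\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}\newcommand{\fc}{\mathfrak c}\newcommand{\so}{\mathfrak{so}}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}\newcommand{\cU}{\mathcal U}\newcommand{\cY}{\mathcal Y}
\newcommand{\eps}{\varepsilon}\newcommand{\vp}{\varphi}\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\ind}{ind}
\newtheorem{theorem}{Theorem}[section]
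\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title[The Toledo invariant and homotopy type]{Higgs bundles, the Toledo invariant\\ and the homotopy type of spaces of flat connections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a simple Lie group of Hermitian type and $P$ a principal $G$-bundle over a closed surface. By the Milnor--Wood inequality, $P$ has no flat connection if its Toledo invariant exceeds a certain bound. We prove that if the Toledo invariant lies at distance $\delta$ below the bound, then the space of flat connections on $P$ is $(\eps\delta-b)$-connected, where $\eps>0$ and $b$ depend only on $G$. For groups of tube type this order of growth is optimal. The homotopy groups and cohomology of the representation varieties are thus determined in a linear range. We also treat maximal representations, and show that the corresponding statement fails for $\mathrm{SL}(2m+1,\R)$, whose stable Betti numbers we compute.
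\end{abstract}

\maketitle

\section{Introduction}

Through non-abelian Hodge theory, the topology of the space of representations of a surface group in a real Lie group $G$ can be studied with Higgs bundles. For compact $G$ this topology is well understood since the work of Atiyah and Bott \cite{AB}. For non-compact real forms, most of the literature concerns connected components (see \cite{BCGGO,Bra}). Biquard, Garc\'ia-Prada and Rubio \cite{BGR} gave an intrinsic treatment of the Toledo invariant for groups of Hermitian type, as a first step towards a general study of the topology of the moduli spaces. In this paper we go beyond $\pi_0$. We determine the homotopy type in a range of degrees, for all groups of Hermitian type, and show that this range is governed by the Toledo invariant.

Let $X$ be a compact Riemann surface of genus $g\ge2$, and let $G$ be a connected non-compact simple real Lie group with finite centre and maximal compact subgroup $H$. For a principal $G$-bundle $P$ on $X$, let $\cF(P)$ be the space of flat connections. Let $\cF^s(P)$ be the subspace of those whose holonomy is reductive and has trivial centralizer in the adjoint group. If $G$ is of Hermitian type and of real rank $r$, then $P$ has a Toledo invariant $\tau$, normalized as in \cite{BGR}. We call
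$$\delta=r(2g-2)-|\tau|$$
the \textbf{defect} of $P$. The Milnor--Wood inequality \cite{BIW,BGR} says that $\cF(P)$ is empty if $\delta<0$. Our main result, proved in Section \ref{sec:codim}, is the following.

\begin{theorem}\label{A}
Let $G$ be of Hermitian type. There are constants $\eps>0$ and $b$, depending only on $G$, such that for every $g\geq2$ and every $P$ the spaces $\cF(P)$ and $\cF^s(P)$ are $(\eps\delta-b)$-connected. If $G$ is of tube type and $0\le\delta<g$, then $\cF(P)$ is not $\delta$-connected.
\end{theorem}

Here ``$n$-connected'' means that $\pi_j=0$ for all integers $j\le n$, and includes non-emptiness when $n\ge-1$. The space of all connections is contractible, so Theorem \ref{A} is an $h$-principle for the flatness equation. The first bound is uniform in the genus, and applies when $\delta$ is much smaller than $g$.

Dividing by gauge groups gives the following. Write $\Hom_P$ for the space of homomorphisms $\pi_1X\to G$ with underlying bundle $P$, and $\mathcal R^s_P$ for the corresponding open part of the character variety defined by $\cF^s(P)$.

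\begin{corollary}\label{cor}
Let $G$ be an adjoint group of Hermitian type. In degrees at most $\eps\delta-b$, the classifying maps
$$\Hom_P\to\Map_*(X,BG)_P,\qquad \mathcal R^s_P\to\Map(X,BG)_P$$
induce isomorphisms on homotopy groups and on integral cohomology. In particular, once $\eps\delta-b\ge1$, both spaces have fundamental group $\pi_1(G)^{2g}$. In the same range, $H^*_G(\Hom_P;\mathbb Q)$ and $H^*(\mathcal R^s_P;\mathbb Q)$ are free on the Atiyah--Bott classes, with Poincar\'e series
$$A_H(t)=\prod_i\frac{(1+t^{2d_i-1})^{2g}}{(1-t^{2d_i})(1-t^{2d_i-2})}.$$
Here the $d_i$ are the degrees of the basic invariants of $H$, and the factor $1-t^0$ is omitted.
\end{corollary}

When $\delta=0$ another model takes over. It is a homotopical counterpart of the Cayley correspondence of \cite{BGR}. For $G$ of tube type, write the Shilov boundary as $H/H'$.

\begin{theorem}\label{B}
Let $G$ be an adjoint group of tube type, not locally isomorphic to $\mathrm{Sp}(2n,\R)$. The homotopy quotient by $G$ of the space of representations with $\tau=-r(2g-2)$ is joined to $\Map(X,BH')$ by a chain of $(g-b)$-connected maps, where $b$ depends only on $G$.
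\end{theorem}

Outside the Hermitian case, the answer depends on the magical $\mathfrak{sl}_2$-triples of \cite{BCGGO}. The groups in the first part of the next theorem are exactly the non-Hermitian groups that have no such triple.

\begin{theorem}\label{C}
There is a constant $b$, depending only on $G$, such that:
\begin{enumerate}
\item If $G$ is complex, or locally isomorphic to $\mathrm{SU}^*(2n)$, $\mathrm{Sp}(p,q)$, $\mathrm{SO}(1,n)$ with $n\ge3$, $\mathrm E_6^{-26}$ or $\mathrm F_4^{-20}$, then $\cF(P)$ and $\cF^s(P)$ are $(g-b)$-connected.
\item If $G=\mathrm{SL}(2m+1,\R)$, then in degrees less than $g-b$ the equivariant Poincar\'e series of $\Hom(\pi_1X,G)$ is $3A_H(t)$.
\end{enumerate}
\end{theorem}

In (2) there are only two topological types, and the Hitchin component contributes just $1$ \cite{Hi92}. The rest of the third copy of $A_H$ lies in the other two components. So the $h$-principle fails on these as well, however large the genus.

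For compact groups, connectivity results of this kind go back to \cite{AB,DU,Ram}. For $\mathrm{PSL}(2,\R)$ and $\tau\ne0$, Theorem \ref{A} follows from Hitchin's description of the components as vector bundles over $\Sym^\delta X$ \cite{Hi87}. The closest earlier work is that of Bradlow, Garc\'ia-Prada and Gothen \cite{BGG08}, who computed a range of homotopy groups for $\mathrm{GL}(n,\C)$ and, under numerical hypotheses, for $\mathrm U(p,q)$. The cohomology for $\mathrm U(2,1)$ was computed in \cite{Got,WW}. We make no attempt to optimize $\eps$ and $b$, and our results give no information in small genus.

The proof has two parts. The first shows that, outside a set of large codimension, the moduli space retracts to a space of pairs $(E,\vp^+)$ with $\vp^+$ generically of maximal rank. The second shows that this space of pairs is highly connected. Close to the Milnor--Wood bound a general bundle $E$ carries no $\vp^+$, so the second part cannot be done by Riemann--Roch on $X$. Instead we cut $X$ along circles, in the spirit of McDuff and Segal \cite{McD,Seg}, and reduce to a problem on $\PP^1$.

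Section \ref{sec:alg} contains the Lie theory. Section \ref{sec:higgs} compares flat connections with semistable Higgs bundles. Section \ref{sec:pairs} proves the $h$-principle for pairs. Section \ref{sec:codim} gives the codimension estimates and proves Theorems \ref{A} and \ref{B}. Section \ref{sec:other} proves Theorem \ref{C}.

\section{Groups of Hermitian type and gradings}\label{sec:alg}

Flat connections on $P$ and on $P/Z(G)$ are the same, so from now on $G$ is adjoint. The letters $\eps>0$ and $b$ denote constants depending only on $G$, which may change from line to line. Put $L=H^\C$, and let $\fg=\fh\oplus\fm$ be the \emph{complexified} Cartan decomposition, with involution $\theta$. Given a semisimple element of $\fh$ with real eigenvalues, $\fh_k$, $\fm_{\le k}$ and so on denote the corresponding sums of eigenspaces.

\subsection{The open orbit}
Let $G$ be of Hermitian type. We recall some notions from \cite[\S2 and Appendix]{BGR}. We have $\fm=\fm^+\oplus\fm^-$, and we put $V=\fm^+$. Let $Z\in\fh$ be the central element acting by $\pm1$ on $\fm^\pm$. Normalize the invariant form so that long roots have square length $2$. The Toledo character is then $\chi_T=2\langle Z,\cdot\rangle$.

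The group $L$ acts faithfully on $V$ and contains the scalars. Its orbits are classified by rank. The open orbit $\cO$ contains $e=\sum_{1}^r e_{\gamma_i}$, where the $\gamma_i$ are strongly orthogonal roots. The element $h_e=\sum h_{\gamma_i}$ acts on $V$ with eigenvalues $2$ and $1$, with eigenspaces $V_T$ and $V'$. It acts on $\fh$ with eigenvalues $0,\pm1$, and $\ad e$ maps the $(-1)$-eigenspace isomorphically onto $V'$. The non-negative eigenspaces form a parabolic subalgebra $\fp_e\subset\fh$. On the Jordan algebra $V_T$ there is an irreducible determinant $\det$, of degree $r$ and character $\langle h_e,\cdot\rangle$.

The group $G$ is of tube type exactly when $V'=0$. In that case $\cO=\{\det\ne0\}=L/H'^\C$ retracts onto the Shilov boundary, and $\det$ induces an isomorphism $\pi_1\cO\cong\Z$. Otherwise $V\setminus\cO$ has codimension at least two, so $\cO$ is simply connected.

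\begin{lemma}\label{par}
Let $\fp\subsetneq\fh$ be a parabolic subalgebra containing the stabilizer $\fh^e$ of $e$. Then either $G$ is not of tube type and $\fp=\fp_e$, or $G$ is locally $\mathrm{SO}(2,3)$.
\end{lemma}

\begin{proof}
In the tube case $\fh^e$ is one of $\mathfrak{sl}_n$, $\so_n$, $\mathfrak{sp}_{2n}$, $\mathfrak f_4$, and $\fh\cong\fh^e\oplus V$ as $\fh^e$-modules. The invariants in $V$ are the multiples of $e$. So the centralizer of $\fh^e$ in $[\fh,\fh]$ is the centre of $\fh^e$. This is non-zero only if $\fh^e=\so_2$, that is, for $\mathrm{SO}(2,3)$. In all other cases the reductive algebra $\fh^e$ lies in no proper Levi subalgebra, and hence in no proper parabolic.

In the non-tube case $\fh^e$ contains the nilradical of $\fp_e$, so $\fp\cap\fp_e$ is parabolic. Its image in the Levi factor of $\fp_e$ contains the stabilizer of $e$. The maximal subtube is never that of $\mathrm{SO}(2,3)$, so by the tube case this image is the whole Levi factor. Thus $\fp\supset\fp_e$. Finally, $\fp_e$ is maximal in each of the three non-tube families.
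\end{proof}

Fix a Cartan subalgebra of $\fh$. For a real element $\mu$ of it, set
$$\Phi(\mu)=\sum_\alpha\alpha(\mu)_--\sum_\beta\beta(\mu)_-,\qquad x_-=\max(-x,0),$$
where $\alpha$ runs over the roots of $\fh$ and $\beta$ over the weights of $V$.

\begin{lemma}\label{phi}
If $V_{\ge0}$ meets $\cO$ and $\beta(\mu)\le0$ for some $\beta$, then $\Phi(\mu)\ge\eps\chi_T(\mu)$.
\end{lemma}

\begin{proof}
These $\mu$ form a finite union of closed polyhedral cones on which $\Phi$ is linear. So it suffices to show that $\Phi(\mu)\ge0$, and that $\Phi(\mu)=0$ implies $\chi_T(\mu)\le0$.

Let $u\in V_{\ge0}\cap\cO$. Then $\ad u$ maps $\fh/\fh_{\ge t}$ onto $V/V_{\ge t}$ for every $t$. Hence
$$\Phi(\mu)=\int_{-\infty}^0(\dim\fh_{<t}-\dim V_{<t})\,dt\ge0 .$$
If equality holds, then $\fh/\fh_{\ge0}\to V/V_{\ge0}$ is injective, so $\fh^u\subset\fh_{\ge0}$. By Lemma \ref{par} there are three cases.
\begin{itemize}
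\item The element $\mu$ is central. Then $\mu=0$.
\item We have $\fh_{\ge0}=\fp_u$. Then $\mu$ acts by some $c\ge0$ on $V_T$ and by $c-\lambda$ on $V'$, with $\lambda>0$. So $\Phi=\min(c,\lambda)\dim V'$, which forces $c=0$.
\item The group is $\mathrm{SO}(2,3)$, and the weights are $c+\lambda,c,c-\lambda$ with $c\ge0$ and $\lambda>0$. Then $\Phi=\min(c,\lambda)$, so again $c=0$.
\end{itemize}
In each case the trace of $\mu$ on $V$, a positive multiple of $\chi_T(\mu)$, is at most $0$.
\end{proof}

\subsection{Critical gradings}
Now let $G$ be arbitrary. Let $\zeta\in\fh$ be semisimple with rational eigenvalues, and let $L_0\subset L$ be its centralizer. We call $\zeta$ \textbf{critical} if it is not central in $\fh$ and
$$\ad u:\fh_{>0}\longrightarrow\fm_{>1}$$
is bijective for some $u\in\fm_1$. In that case let $D(u)$ be the determinant of this map, and put $U=\{D\ne0\}\subset\fm_1$.

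A triple $(f,h,u)$ with $u\in\fm$ and $h\in\fh$ is \emph{magical} if its centralizer lies in $\fh$ and all highest weight vectors of positive weight lie in $\fm$. We use the classification in \cite[Theorems C and 3.1]{BCGGO}. Magical triples occur exactly for split groups, groups of tube type, $\mathrm{SO}(p,q)$ with $p,q\geq2$, and the quaternionic forms of $\mathrm F_4,\mathrm E_6,\mathrm E_7,\mathrm E_8$. For $\mathrm{SL}(n,\R)$ they are principal. For a Hermitian group, either $h=\pm2Z$, or the triple is principal and the group is symplectic. In both cases $\chi_T$ vanishes on the centralizer of the triple, and $\chi_T(h/2)=\pm r$.

\begin{proposition}\label{crit}
Let $\zeta$ be critical.
\begin{enumerate}
\item The group $G$ is of Hermitian type or has a magical triple. If $G=\mathrm{SL}(n,\R)$, then $\zeta=h/2$ for a principal triple.
\item If $G$ is of tube type, it is locally $\mathrm{Sp}(2n,\R)$.
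\item If $G$ is of Hermitian type, there exist a rational central element $w$ of $\fh_0$ with $[w,\fm_1]=0$, an integer $N>0$, and a unit $p$ of $\C[U]$, such that $p$ is homogeneous of degree $\pm Nr$ and semi-invariant under $L_0$ with character $N(\chi_T+\langle w,\cdot\rangle)$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $G$ is complex then $\fm\cong\fh$, so $\dim\fh_k=\dim\fh_{k+1}$ for all $k>0$, which is impossible. Thus $\fg$ is simple.

The group $L_0$ has finitely many orbits on $\fm_1$ \cite{Vin}, so the affine variety $U$ contains a unique closed orbit. Choose $u$ in it. Then $u\ne0$, and its stabilizer is reductive by Matsushima's theorem. Complete $u$ to a triple $(f,h,u)$ with $h\in\fh_0$ and $f\in\fm_{-1}$. Let $\fc$ be the centralizer of the triple, and put $z=\zeta-h/2\in\fc\cap\fh$.

Decompose $\fg$ into $\theta$-stable irreducible modules for the triple, each with a highest weight $n$ and a $z$-eigenvalue $t$. The $\zeta$-weights of such a module run from $t-n/2$ at the bottom to $t+n/2$ at the top, and lie alternately in $\fh$ and $\fm$. Since $u\in U$, a top vector in $\fh$ has $\zeta$-weight at most $0$, and a bottom vector in $\fm$ has $\zeta$-weight at most $1$. Combining this with duality under the invariant form leaves the following types:
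\begin{itemize}
\item[(a)] $n=t=0$, contained in $\fh$;
\item[(b)] $n$ even, both ends in $\fm$, and $|t|\le n/2+1$;
\item[(c$^+$)] $n$ odd, top in $\fm$, and $t\ge n/2$;
\item[(c$^-$)] the duals of the modules of type (c$^+$).
\end{itemize}
In (c$^+$) the inequality is strict. Otherwise the top vectors of the dual modules would give a non-zero ideal of nilpotent elements in the reductive algebra $\fh_0^u$. It follows that $\fh_0^u=\fc\cap\fh$, and $z$ is central in this algebra.

\emph{Suppose that no $n$ is odd.} An element of $\fc\cap\fm$ sends top vectors of positive weight into $\fh$, hence to zero. So it commutes with all the non-trivial modules. The elements of $\fc$ with this property form a proper ideal of $\fg$. Hence $\fc\cap\fm=0$ and the triple is magical.

If the triple is principal, then $\fc=0$ and $\zeta=h/2$. If $h=\pm2Z$, then $z\ne0$ because $\zeta$ is not central. So $\fc\cong\fh^e$ has a centre, and $G$ is locally $\mathrm{SO}(2,3)\sim\mathrm{Sp}(4,\R)$. In the Hermitian case we take $w=0$.

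\emph{Suppose that some $n$ is odd.} Let $O^\pm$ be the sum of the modules of type (c$^\pm$), and let $\fg^{ev}$ be the sum of the others. Take modules in $O^+$ with data $(n,t)$ and $(n',t')$. A non-zero component of their bracket has data $(n+n'-2j,\,t+t')$ and is of type (b). As $t+t'>(n+n')/2$, this forces $j=0$. But for $j=0$ the top vector lies in $[\fm,\fm]\subset\fh$. Hence $[O^+,O^+]=0$, and likewise $[O^-,O^-]=0$.

The spaces $O^\pm$ are maximal isotropic in $O^+\oplus O^-$, so invariance of the form gives $[\fg^{ev},O^\pm]\subset O^\pm$. Thus $O^-\oplus\fg^{ev}\oplus O^+$ is a $\Z$-grading of $\fg$, defined by an element $w_0\in\fc\cap\fh$. We claim that $n=1$ throughout $O^+$. We go through the list of gradings with three steps, recalling that all $h$-weights on $O^+$ are odd.
\begin{itemize}
\item The modules $S^2A$ and $\Lambda^2A$ (with $\dim A\geq3$) of $\mathfrak{gl}(A)$ always have an even weight. So does the $27$-dimensional module of $\mathfrak e_6$, as its dimension is odd. These cases do not occur.
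\item Let $O^+=A\otimes B^*$ in type A. The involution $\theta$ does not exchange $\mathfrak{sl}(A)$ and $\mathfrak{sl}(B)$. If it did, then $u=u_1-\theta u_1$, and $u_1+\theta u_1\in\fh$ would be a top vector of weight $2$. So $\theta$ is induced by involutions of $A$ and $B$. If $u$ acted non-trivially on both, the first two Clebsch--Gordan components of a tensor product would have tops of opposite parity. So $u$ acts on one factor only, say $A$. Then $u^2\in\mathfrak{sl}(A)$ lies in $\fh$, commutes with $u$ and has weight $4$. Hence $u^2=0$.
\item Let $O^+=A$ be the vector module of $\so(A)$. Write an isotypic component as $S^n\C^2\otimes M$, with $M$ symplectic. For $0\ne y\in\mathfrak{sp}(M)$, the element $u^2\otimes y\in\so(A)$ lies in $\fh$, commutes with $u$ and has weight $4$. Hence $n=1$.
\item Let $O^+$ be a half-spin module of $\so_{10}$. By the argument of the even case, $u$ is magical in $\so_{10}$. So it has Jordan type $[2p-1,1^{11-2p}]$ and real form $\so(p,10-p)$, with $2\le p\le5$ \cite[Theorem 3.1]{BCGGO}. Since $\theta$ preserves $O^+$, $p$ is even. For $p=4$ the weights $\pm3\pm2\pm1$ are even. For $p=2$ they are $\pm1$.
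\end{itemize}
This proves the claim.

The algebra $\fg^{ev}$ acts faithfully on $O^+$. So its $h$-weights are at most $2$. Moreover $\fc\cap\fm$, which kills the tops of $O^+$, is zero. It follows that $(h+w_0)/2$ acts by $0$ on $\fh$ and by $\pm1$ on $\fm$. So $G$ is of Hermitian type, $2Z=\pm(h+w_0)$, the element $u$ has rank $r$, and $G$ is not of tube type. By the strict inequality in (c$^\pm$), both $\fh_0$ and $\fm_1$ lie in $\fg^{ev}$. We take $w=\mp w_0$, so that $\chi_T+\langle w,\cdot\rangle=\pm\langle h,\cdot\rangle$.

This proves (1) and (2). For (3), in both cases the character $\psi=\chi_T+\langle w,\cdot\rangle$ vanishes on $\fh_0^u$, and $\psi(\zeta)=\psi(h/2)=\pm r$. A multiple $N\psi$ therefore defines a nowhere vanishing semi-invariant function on the closed orbit. By complete reducibility it extends to a semi-invariant $p\in\C[U]$. The zero set of $p$ is closed, invariant, and misses the unique closed orbit, so it is empty. The degree of $p$ is $N\psi(\zeta)$.
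\end{proof}

The triples of the odd case are those of maximal representations in non-tube groups, which are studied by Hsiao \cite{Hs} under the name of odd magical triples.

\section{Higgs bundles and flat connections}\label{sec:higgs}

\subsection{Basic facts}
Reduce $P$ to $H$, and let $E$ be the associated smooth $L$-bundle, with gauge group $\cG$. Let $\cA$ be the affine space of holomorphic structures on $E$. A $G$-Higgs bundle is a pair $(A,\vp)$, with $A\in\cA$ and $\vp$ a holomorphic section of $E(\fm)\otimes K$. Let $\cB$ be the space of semistable pairs and $\cM$ the corresponding stack, whose homotopy type is the homotopy quotient of $\cB$ by $\cG$. For an open substack $\cU$ we write $\widetilde\cU$ for the corresponding space of pairs. As in \cite{AB}, general position arguments in spaces of pairs are carried out in finite-dimensional slices.

We use the following standard facts \cite{GGM,Sch,Si94}.
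\begin{itemize}
\item[(F1)] A $G$-Higgs bundle is semistable if and only if its adjoint Higgs bundle is. Suppose a Higgs bundle is filtered by semistable ones of slope at most $0$. Then subsheaves killed by the Higgs field have degree at most $0$, and the space of sections killed by it has dimension at most the rank.
\item[(F2)] Let $L'\subset L$ be a subgroup preserving a subspace $W\subset\fm$. The stack of $L'$-bundles with a section of $E(W)\otimes K$ has deformation complex $C=[E(\mathrm{Lie}\,L')\to E(W)\otimes K]$. Locally it is cut out by $h^2(C)$ equations in a smooth stack of dimension $-\chi(C)+h^2(C)$. For $\cM$ we have $-\chi(C)=d_G:=(g-1)\dim G$.
\item[(F3)] Semistable $G$-Higgs bundles framed at a point form a scheme $R$ with an action of $L\times\C^*$. Its good quotient by $L$ is the moduli space $M$, and $\lim_{t\to0}t\cdot x$ exists for all $x\in M$. The space $M$ is homeomorphic to the character variety and to the moduli space of solutions of Hitchin's equations.
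\end{itemize}
We call a flat connection, or the corresponding Higgs bundle, \emph{irreducible} if the holonomy is reductive with finite centralizer.

\subsection{Comparison of homotopy types}
For $\mathrm{SL}(2,\C)$ the next statement is proved in \cite{DWW} using heat flows.

\begin{lemma}\label{nah}
The natural maps from the space of solutions of Hitchin's equations to $\cF(P)$ and to $\cB$ are weak equivalences. The same holds for the irreducible loci.
\end{lemma}

\begin{proof}
The based gauge groups for $H$, $G$ and $L$ are homotopy equivalent and act freely. So it suffices to treat the maps $\iota:\cN\to R'$, where $\cN$ is the real analytic space of framed solutions and $R'$ is either $\Hom_P$ or $R$. Let $q:R'\to M$ be the quotient map.

Locally over $M$, the space $R'$ retracts along the fibres of $q$ onto a Kempf--Ness set \cite{RS}. That set is proper over $M$, and its fibre over $x$ is a deformation retract of the closed orbit $O_x$. Hence, for a local system on $R'$, the stalk at $x$ of its derived direct image under $q$ is the cohomology of $O_x$.

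The map $q\iota$ is proper, because $\cN/H=M$. Its fibre $\cN_x$ is an $H$-orbit, whose stabilizer is a maximal compact subgroup of the stabilizer of $O_x$. So $\cN_x\to O_x$ is a homotopy equivalence. Thus $\iota$ induces isomorphisms on these stalks, and hence on cohomology with all local coefficients. The same reasoning applies to the stacks on $M$ of covering spaces of $R'$ and of $\cN$. It shows that $\iota$ is an equivalence of fundamental groupoids. Therefore $\iota$ is a weak equivalence. The argument applies over any open subset of $M$.
\end{proof}

\begin{lemma}\label{remove}
Let $\cU\subset\cM$ be an open substack of irreducible objects whose complement has dimension at most $d_G-k$, with $k\ge1$. Then the inclusions of $\widetilde\cU$ in $\cB$ and in its irreducible locus are $(k-1)$-connected. Moreover, the inclusion of $\cF^s(P)$ in the space of irreducible flat connections is $(2g-b)$-connected.
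\end{lemma}

\begin{proof}
The irreducible locus is smooth of dimension $d_G$. So by (F2), $R$ is a local complete intersection of pure dimension. Removing a closed analytic subset of codimension at least $k$ from such a space gives a $(k-1)$-connected pair, by Hamm and L\^e \cite{HL}.

The irreducible representations form a manifold of dimension $(2g-1)\dim G$. Those with non-trivial centralizer take values in a conjugate of one of countably many subgroups of smaller dimension. So they form a closed semialgebraic set of dimension at most $2g(\dim G-1)+\dim G$.
\end{proof}

The following is the version for $G$ of Simpson's filtration \cite{Si10}.

\begin{lemma}\label{filt}
Let $(E,\vp)$ be semistable. There are a rational semisimple $\zeta\in\fh$ and a reduction of $E$ to the parabolic subgroup with Lie algebra $\fh_{\le0}$, such that $\vp$ takes values in $\fm_{\le1}$ and the graded object $(E_0,\vp_0)$ is semistable. Here $E_0$ is an $L_0$-bundle and $\vp_0$ takes values in $\fm_1$.
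\end{lemma}

\begin{proof}
Let $x\in R$ represent $(E,\vp)$, and let $O$ be the closed orbit over $\lim_{t\to0}t\cdot[x]$. Work over an invariant affine neighbourhood of this limit. Let $\C^*$ also act on $\C$ with weight one. The closed orbit $O\times\{0\}$ lies in the closure of the $L\times\C^*$-orbit of $(x,1)\in R\times\C$. By the Hilbert--Mumford criterion it is reached along a one-parameter subgroup, whose $\C^*$-component has some weight $n>0$. This gives an equivariant family over $\C$. By the Rees construction, such a family is a reduction as stated, defined by a cocharacter $n\zeta$.
\end{proof}

\section{An $h$-principle for holomorphic pairs}\label{sec:pairs}

Let $G$ be of Hermitian type. Let $Y$ be the space of pairs $(A,\vp)$, where $A\in\cA$ and $\vp$ is a holomorphic section of $E(V)\otimes K$ that lies generically in $\cO$. No stability is imposed. Let $\cY$ be the corresponding stack. The cokernel of its deformation complex is a torsion sheaf, so $h^2=0$ and $\cY$ is smooth. In the tube case $\det\vp$ has $\tau+r(2g-2)$ zeros, and this number is $\delta$ when $\tau\le0$.

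\begin{theorem}\label{pairs}
If $G$ is not of tube type, $Y$ is weakly contractible. If $G$ is of tube type and $\tau\le 0$, then $Y$ is $(\eps\delta-b)$-connected.
\end{theorem}

The proof occupies this section. Since $L$ contains the scalars, we may absorb any holomorphic twisting line bundle into $E$.

\subsection{Pairs on a disc}
Let $\Delta$ be a closed disc, with $E$ trivialized over it. Let $Y(\Delta)$ be the space of smooth solutions of $\db_A\vp=0$ on $\Delta$ with $\vp(\partial\Delta)\subset\cO$. Let $\mathcal J$ be the space of infinite jets along $\partial\Delta$ of formal solutions with the same boundary condition.

\begin{lemma}\label{fib}
The restriction $Y(\Delta)\to\mathcal J$ is a Serre fibration, and $\mathcal J\to\Map(S^1,\cO)$ is a weak equivalence.
\end{lemma}

\begin{proof}
Where $\vp\in\cO$, the map $\ad\vp:\fh\to V$ is onto and has a right inverse depending smoothly on $\vp$. So there $\vp$ may be chosen freely, and the admissible $A$ form an affine space. This proves the second statement.

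For the first, take a compact family of solutions and a homotopy of their jets. Subdivide time so that, on each interval $[t_0,t_1]$, the segments from $\vp_{t_0}(x)$ to $\vp_t(x)$ lie in $\cO$ for all $x\in\partial\Delta$. By Borel's lemma with parameters, we can realize the change of jets by a change of $(A,\vp)$ supported in a collar. We take the collar so thin that $\vp_t\in\cO$ on it. The error $\db_{A_t}\vp_t$ is supported in the collar, is flat along $\partial\Delta$, and vanishes at $t_0$. We remove it by correcting $A_t$ with the right inverse.
\end{proof}

Thus the weak homotopy type of a fibre depends only on the homotopy class of the loop $\vp|_{\partial\Delta}$. In the tube case this class is given by the winding number $v$ of $\det\vp$, and we write $F_v$ for the fibre. In the non-tube case there is a single class, and we write $F$.

\begin{proposition}\label{disc}
The space $F_v$ is $(\eps v-b)$-connected, and $F$ is weakly contractible.
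\end{proposition}

\begin{proof}
Write $\PP^1=\Delta\cup\Delta'$, where $\Delta'$ has a coordinate $y$ centred at $\infty$. In the tube case let $\eta\in\{0,1\}$ be the parity of $v$. Otherwise put $\eta=0$. On the trivial bundle over $\Delta'$ take $A=0$ and
$$\vp_0=y^\eta e_{\gamma_1}+e_{\gamma_2}+\dots+e_{\gamma_r}.$$
In the tube case, clutch with a power of the cocharacter $h_{\gamma_1}$ so that the winding number seen from $\Delta$ is $v$. The resulting bundle $E$ on $\PP^1$ has $\chi_T$-degree $n=v+\eta$. In the non-tube case, clutch with scalars so that the $\chi_T$-degree $n$ is as large as we please.

Let $\cA'$ be the affine space of holomorphic structures on $E$ that vanish on $\Delta'$. Let $T$ be the space of holomorphic pairs $(A,\vp)$ on $\PP^1$ such that $A\in\cA'$ and $\vp$ has the same $1$-jet at $\infty$ as $\vp_0$. Every such $\vp$ lies generically in $\cO$. It suffices to prove the following two claims.

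\emph{The space $T$ is weakly equivalent to the fibre.} Let $T'\subset T$ be the subset where $\vp\in\cO$ on $\Delta'\setminus\{\infty\}$. For $0<\lambda\le1$, consider
$$\vp(y)\longmapsto\lambda^{-\eta h_{\gamma_1}/2}\,\vp(\lambda y).$$
Extend these maps to a path of automorphisms of $E$ covering the dilations of $\PP^1$. They preserve $T$ and $T'$, and for small $\lambda$ they move any compact subset of $T$ into $T'$. So $T'\to T$ is a weak equivalence.

The eigenvalues of $h_{\gamma_1}/2$ on $V$ are at most $1$. So as $\lambda\to0$ the same formula contracts the space of admissible $\vp|_{\Delta'}$ to $\vp_0$. By Lemma \ref{fib}, $T'$ fibres over this contractible space, with fibre $F_v$ or $F$.

\emph{The space $T$ is $(\eps n-b)$-connected.} Forms supported in any open set represent all classes in $H^1$ of a vector bundle. It follows that $T$ is a manifold, and that $\cA'$ is a versal family at each point.

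Stratify $\cA'$ by the Grothendieck splitting type $\mu$, a cocharacter with $\chi_T(\mu)=n$. The stratum of $\mu$ has complex codimension
$$h^1(E(\fh))\ge\sum_\alpha\alpha(\mu)_--b.$$
Call $\mu$ good if $\beta(\mu)\ge1$ for all weights $\beta$ of $V$, and bad otherwise. Over the good locus $H^1(E(V)(-2\infty))=0$, so there $T\to\cA'$ is a bundle of affine spaces.

The average of the $\beta(\mu)$ is a fixed positive multiple of $n$, and the differences of the $\beta$ are sums of roots of $\fh$. So the bad locus has codimension at least $\eps n-b$ in $\cA'$.

Over a bad stratum, the fibres of $T\to\cA'$ exceed the generic dimension by at most
$$h^1(E(V)(-2\infty))\le\sum_\beta\beta(\mu)_-+b.$$
So the preimage of the stratum has codimension at least $\Phi(\mu)-b$ in $T$. If this preimage is non-empty, then $V_{\ge0}$ meets $\cO$, since all sections of $E(V)$ take values in $V_{\ge0}$. By Lemma \ref{phi} the codimension is then at least $\eps n-b$. The claim follows by general position in $\cA'$ and in $T$.
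\end{proof}

\subsection{Pairs on a closed surface}
Choose a wedge of $2g$ circles $\Gamma\subset X$ whose complement is an open disc. Exhaust that disc by closed discs $\Delta_t$, $0<t<1$, with disjoint smooth boundaries and a common interior point $x_0$. Let $Y(N)$ be defined like $Y=Y(0)$, with $K$ replaced by $K(Nx_0)$. There is a natural map $Y\to Y(N)$.

\begin{lemma}\label{poles}
Any map $S^j\to Y$ extends to a map from the ball to $Y(N)$, for $N$ large. The space $Y(N)$ is non-empty for $N$ large.
\end{lemma}

\begin{proof}
Extend the family of holomorphic structures over the ball, which is compact. For large $N$ the spaces $H^0(E(V)\otimes K(Nx_0))$ form a vector bundle over the ball, and surject onto the sum of the fibres at $j+2$ given points of $X$. The sections that miss $\cO$ at all these points have complex codimension at least $j+2$. So we can extend $\vp$ while avoiding them.
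\end{proof}

In the tube case, fix an integer $k\geq0$. Let $W(N)\subset Y(N)$ be the open set where $\det\vp$ has at most $rk$ zeros on $\Gamma$, counted with multiplicity.

\begin{lemma}\label{graph}
The pair $(Y(N),W(N))$ is $k$-connected.
\end{lemma}

\begin{proof}
The deformation complex still has $h^2=0$ after twisting by any negative divisor. So evaluation of jets at finitely many points is a smooth map of stacks.

The jets in $V$ along which $\det$ vanishes to order at least $j$ have complex codimension at least $\lceil j/r\rceil$. Indeed, choose coordinates in which $\det$ is monic of degree $r$ in the first one. Once the other coordinates are fixed, the first must agree to order $j/r$ with one of $r$ Puiseux series.

Hence the pairs with zeros of orders $j_1,\dots,j_l$ at distinct points of $\Gamma$ have real codimension at least
$$\sum_i(2\lceil j_i/r\rceil-1)\ge\frac1r\sum_i j_i.$$
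So the complement of $W(N)$ has real codimension greater than $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pairs}]
Consider first the tube case. Let $W_t(N)$ be the open set where $\det\vp$ has no zero on $\partial\Delta_t$ and at most $rk$ zeros outside $\Delta_t$. These sets cover $W(N)$. For a finite non-empty set $I$ of parameters, let $W_I(N)$ be the intersection of the $W_t(N)$ with $t\in I$, and let $\Delta$ be the smallest of the corresponding discs.

The conditions defining $W_I(N)$ only involve the restriction of $(A,\vp)$ to the closure of $X\setminus\Delta$. Let $B_I$ be the space of solutions on that surface satisfying these conditions. It does not depend on $N$. By Lemma \ref{fib}, $W_I(N)\to B_I$ is a Serre fibration. Its fibres are $F_{v+rN}$ with $v\ge\delta-rk$.

By Proposition \ref{disc}, the map $W_I(0)\to W_I(N)$ is therefore $m$-connected for all $I$ and $N$, where $m=\eps(\delta-rk)-b$. Hence so is $W(0)\to W(N)$ \cite[\S6.7]{tD}. Let $k$ be the largest integer with $k\le m$. We may assume $k\geq0$, since otherwise there is nothing to prove. Note that $k$ is bounded below by a linear function of $\delta$ with positive slope, with coefficients depending only on $G$.

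Take a map $S^j\to Y$ with $j<k$. By Lemma \ref{graph} we may assume that it lands in $W(0)$. By Lemma \ref{poles} it bounds a ball in some $Y(N)$. By Lemma \ref{graph} again it bounds one in $W(N)$. Since $j<m$, it is null-homotopic in $W(0)$. In the same way $W(N)$, and hence $W(0)$, is non-empty. So $Y$ is $(k-1)$-connected.

In the non-tube case, cover $Y(N)$ by the open sets where $\vp(\partial\Delta_t)\subset\cO$. All the fibres are now $F$, so $Y\to Y(N)$ is a weak equivalence. Lemma \ref{poles} finishes the proof.
\end{proof}

\section{The Toledo invariant and codimension estimates}\label{sec:codim}

In the Hermitian case we assume $\tau\le0$, exchanging $\fm^+$ and $\fm^-$ if necessary.

\subsection{Non-central gradings}
Let $(E_0,\vp_0)$ be a semistable graded object as in Lemma \ref{filt}. Its deformation complex is the sum of the complexes $C_k=[E_0(\fh_k)\to E_0(\fm_{k+1})\otimes K]$. Put
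$$\ind=-\sum_{k>0}\chi(C_k).$$
The first part of the next proposition is a quantitative form of the criterion for local minima in \cite{BGG03}.

\begin{proposition}\label{index}
Let $\zeta$ be non-central. The filtered objects of Lemma \ref{filt} with given $\zeta$ and $\ind$ form a stack of dimension at most $d_G-\ind+b$. Moreover, one of the following holds:
\begin{enumerate}
\item $\ind\ge g-1$;
\item $\zeta$ is critical, $\vp_0$ lies generically in $U$, and $\ind$ is the number of zeros of $D(\vp_0)$.
\end{enumerate}
In case (2), if $G$ is of Hermitian type, then $\ind\ge\eps\delta$.
\end{proposition}

\begin{proof}
The deformation complex of a filtered object has graded pieces $C_k$ with $k\le0$. By Serre duality and (F1), $\sum_k h^2(C_k)\le\dim G$. So (F2) gives the dimension bound.

Let $N_k$ be the kernel of $C_k$, and let $Q_k$ be its cokernel modulo torsion. Both $N_k$ and $Q_k^*\otimes K$ are subsheaves of $E_0(\fg)$ killed by $\ad\vp_0$. So they have degree at most $0$, and
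\begin{equation}\label{chi}
-\chi(C_k)\ge(g-1)(\rk N_k+\rk Q_k)+\mathrm{length}(\text{torsion of the cokernel}).
\end{equation}
If one of these ranks is non-zero for some $k>0$, we are in case (1). Otherwise we are in case (2).

In the Hermitian case, take $w$ and $p$ from Proposition \ref{crit}. The eigenbundles of $w$ are direct summands of the adjoint Higgs bundle, so they have degree zero. Hence the character $\langle w,\cdot\rangle$ has degree zero on $E_0$. Thus $p(\vp_0)$ is a meromorphic section of a line bundle of degree $N(\tau\pm r(2g-2))$.

Being a unit on $U$, the function $p$ is a product of integral powers of the irreducible factors of $D$. Hence $|\tau\pm r(2g-2)|\le c\cdot\ind$, for a constant $c$ depending only on $p$ and $D$. Up to conjugation there are finitely many quadruples $(\fh_0,\fm_1,\fh_{>0},\fm_{>1})$, and we can fix $w$ and $p$ for each. So $c$ depends only on $G$.
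\end{proof}

\subsection{Central gradings}
Let $G$ be of Hermitian type with $\tau<0$. Let $C^+=[E(\fh)\to E(V)\otimes K]$, and put $d^+=-\chi(C^+)=\dim\cY$.

\begin{proposition}\label{stable}
\begin{enumerate}
\item The semistable pairs $(E,\vp^+)$ that do not lie in $\cY$ form a stack of dimension at most $d^+-g+b$.
\item The pairs in $\cY$ that are not stable have codimension at least $\min(g,\delta/2)-b$. If $G$ is of tube type and not locally $\mathrm{SO}(2,3)$, the codimension is at least $g-b$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Take a general point of a reduced irreducible family in which $\vp^+$ has constant generic rank less than $r$. The cokernel $Q$ of $C^+$ modulo torsion is non-zero. As in \eqref{chi}, $h^0(Q)\ge g-1$. The natural map $H^1(C^+)\to H^0(Q)$ is onto. It kills the tangent space of the family, because at a general point of $X$ the section $\vp^+$ stays in its $L$-orbit. Since $h^2(C^+)\le b$ by (F1), the bound follows.

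(2) Let $(E,\vp^+)\in\cY$ be not stable. If it is unstable, take the Harder--Narasimhan reduction of the associated $G^\C$-Higgs bundle \cite{DP}, which is $\theta$-invariant by uniqueness. If it is semistable, take a reduction of degree zero. In both cases we get an element $0\ne s\in\fh$ and a reduction to the parabolic with Lie algebra $\fp=\fh_{\le0}$, such that:
\begin{itemize}
\item $\vp^+$ takes values in $V_{\le0}$;
\item the degree $\deg(s)$ of the character $\langle s,\cdot\rangle$ is at most $0$;
\item for $k\geq0$, the graded pieces $E(\fg_k)$ are semistable Higgs bundles of slope at most $0$.
\end{itemize}
By (F1), the deformation complex of the reduced pair has $h^2\le b$. So by (F2), these pairs have codimension at least $-\chi(C'')-b$, where
$$C''=[E(\fh/\fp)\to E(V/V_{\le0})\otimes K].$$
The map in $C''$ is generically onto. Let $\ell$ be the length of its cokernel. Its kernel $N$ has degree at most $0$ by (F1). So
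$$-\chi(C'')\ge(g-1)\rk N+\ell,$$
and we are done unless $N=0$. In that case $\fp$ contains the stabilizer of the generic value of $\vp^+$, and we apply Lemma \ref{par}.

If $\fp=\fh$, then $s=-cZ$ with $c>0$. This gives $\deg(s)=-c\tau/2>0$, which is excluded.

If $G$ is locally $\mathrm{SO}(2,3)$, then $V_{\le0}$ is the orthogonal of an isotropic line in $V=\C^3$. So $\det\vp^+$ is the square of the determinant of $C''$, and $\ell=\delta/2$.

If $\fp=\fp_e$, then $V_{\le0}=V_T$, and $s=\lambda(2Z-h_e)-cZ$ with $\lambda>0$ and $c\ge0$. As $\tau<0$, it follows that $\deg(2Z-h_e)\le0$. Let $z$ be the number of zeros of $\det\vp^+$, computed in $V_T$. Then $z=\deg(h_e)+r(2g-2)$, so $\deg(2Z-h_e)=\delta-z$, and hence $z\ge\delta$. The determinant of $C''$ is a non-constant semi-invariant polynomial on $V_T$, hence a positive power of $\det$. So $\ell\ge z\ge\delta$.
\end{proof}

We now define an open substack $\cU\subset\cM$ of irreducible objects.

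\emph{If $\tau<0$,} let $\cU$ consist of the $(E,\vp^+,\vp^-)$ for which $(E,\vp^+)$ is stable and lies in $\cY$. To see that these are irreducible, consider the centralizer of the stable Higgs bundle $(E,\vp^+)$. It is graded by $Z$, stable under adjoints for the harmonic metric, and has no $\fh$-part. An element $x$ of its $\fm^\pm$-part would give the element $[x,x^*]$ of its $\fh$-part, so $x=0$. Thus $(E,\vp^+)$ is irreducible. Irreducibility is an open condition, invariant under scaling $\vp^-$, so all objects of $\cU$ are irreducible. Scaling $\vp^-$ retracts $\widetilde\cU$ onto the stable locus $Y^{st}\subset Y$.

\emph{If $\tau=0$, or if $G$ is not of Hermitian type,} let $\cU$ consist of the $(E,\vp)$ with $E$ stable and $H^0(E(\fm))=0$. In the Hermitian case we also require $\vp^+\ne0$ and $\vp^-\ne0$. These objects are stable and have no infinitesimal automorphisms in $\fm$, so they are irreducible.

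The bundles $E$ excluded in this second case have codimension at least $g-b$ in $\cA$. For non-stable bundles this follows from Riemann--Roch. If $E$ is stable and $H^0(E(\fm))\ne0$, its unitary holonomy fixes a vector of $\fm$. It then lies in a subgroup of $H$ of smaller dimension, and we count as in Lemma \ref{remove}. Over the remaining bundles, the Higgs fields form a vector bundle, in which the conditions $\vp^\pm=0$ have codimension at least $g-1$. So in this case
\begin{equation}\label{U0}
\widetilde\cU\text{ is }(g-b)\text{-connected.}
\end{equation}

\begin{lemma}\label{central}
The objects of $\cM\setminus\cU$ that admit a filtration with central $\zeta$ have dimension at most $d_G-k$. Here $k=g-b$, except when $\tau<0$ and $G$ is of non-tube type or locally $\mathrm{SO}(2,3)$, in which case $k=\min(g,\delta/2)-b$.
\end{lemma}

\begin{proof}
For central $\zeta$ the graded object is $(E,0)$, $(E,\vp^+)$ or $(E,\vp^-)$.

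If $\tau<0$, only $(E,\vp^+)$ can be semistable. Sections of $E(\fm^+)$ commute with $\vp^+$, so $h^0(E(\fm^+))\le b$ by (F1). By Serre duality, $\vp^-$ therefore varies in a space of dimension at most $\chi(E(\fm^-)\otimes K)+b=d_G-d^++b$. Now apply Proposition \ref{stable}.

If $\tau=0$, the elements $\pm Z$ have degree zero, so $E$ is semistable in all three cases. It is also semistable if $G$ is not Hermitian, since then $\zeta=0$. So $h^0(E(\fm))\le b$, and the bound follows from the count preceding \eqref{U0}.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{A} and Corollary \ref{cor}]
There are countably many types of filtration, and $\delta\le r(2g-2)$. So Lemma \ref{filt}, Proposition \ref{index} and Lemma \ref{central} give
$$\dim(\cM\setminus\cU)\le d_G-(\eps\delta-b).$$
The space $\widetilde\cU$ is $(\eps\delta-b)$-connected. For $\tau=0$ this is \eqref{U0}. For $\tau<0$ it follows from Theorem \ref{pairs}, Proposition \ref{stable}(2) and general position in the manifold $Y$. Lemmas \ref{remove} and \ref{nah} now give the connectivity of $\cF(P)$ and $\cF^s(P)$.

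Next let $G$ be of tube type with $0\le\delta<g$. Every semistable Higgs bundle satisfies $\tau\ge-\rk(\vp^+)(2g-2)$ \cite[\S4.2]{BGR}, so $\det\vp^+\not\equiv0$. The map $\cM\to\mathrm{Pic}^\delta X$ given by the determinant line bundle therefore factors through $\Sym^\delta X$. Since $\delta+1\le g$, there is a non-zero holomorphic $(\delta+1)$-form on $\mathrm{Pic}^\delta X$. Its class is non-zero on $B\cG$ \cite{AB}, but vanishes on $\Sym^\delta X$, and hence on $\cM$. So $H^{\delta+1}(B\cG;\C)\to H^{\delta+1}(\cM;\C)$ is not injective. Thus $\cB$ is not $\delta$-connected, and neither is $\cF(P)$.

For the corollary, the homotopy fibres of the two classifying maps are $\cF(P)$ and $\cF^s(P)$. The group of components of the gauge group, based or not, is $H^1(X;\pi_1G)$. The rational cohomology of $B\cG$ is computed as in \cite{AB}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
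By Proposition \ref{crit}(2) there is no critical grading. So Proposition \ref{index} and Lemma \ref{central} give $\dim(\cM\setminus\cU)\le d_G-g+b$. Together with Lemma \ref{remove} and Proposition \ref{stable}(2), this shows that the $\cG$-equivariant maps
$$\cB\longleftarrow\widetilde\cU\longrightarrow Y^{st}\longrightarrow Y$$
are $(g-b)$-connected.

Since $\delta=0$, every $\vp$ in $Y$ lies everywhere in $\cO=L/H'^\C$. Conversely, for any smooth section $\vp$ with values in $\cO$, the $A$ with $\db_A\vp=0$ form a non-empty affine space. So $Y$ is weakly equivalent to the space of smooth reductions to $H'^\C$ of the $L$-bundle $E\otimes K$. Take homotopy quotients by $\cG$, and then the union over all $P$ with $\tau=-r(2g-2)$. The result is $\Map(X,BH')$, and Lemma \ref{nah} finishes the proof.
\end{proof}

\section{Groups not of Hermitian type}\label{sec:other}

\begin{proof}[Proof of Theorem \ref{C}]
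(1) By Proposition \ref{crit}(1), these groups have no critical grading. So Proposition \ref{index} and Lemma \ref{central} give $\dim(\cM\setminus\cU)\le d_G-g+b$. We conclude by \eqref{U0} and Lemmas \ref{remove} and \ref{nah}.

(2) Here $L=\mathrm{SO}(2m+1,\C)$, and the only critical grading is the principal one. For it, $L_0$ is a maximal torus, with standard characters $\epsilon_1,\dots,\epsilon_m$. The weights of $\fm_1$ are the simple roots $\alpha_j=\epsilon_j-\epsilon_{j+1}$ for $j<m$, and $\alpha_m=\epsilon_m$. They form a basis of the character lattice. The positive weights of $\fm$ are those of $\fh$ together with the $2\epsilon_i$. So $D$ has character
$$2\sum_i\epsilon_i-\sum_j\alpha_j=\sum_j(2j-1)\alpha_j,$$
that is, $D=\prod_j x_j^{2j-1}$ in the coordinates of $\fm_1$.

The graded objects with $\ind<g-1$ and non-central $\zeta$ are therefore parametrized by the projective manifolds
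$$\Sigma_d=\prod_j\Sym^{d_j}X,\qquad \ind=\sum_j(2j-1)d_j,$$
where $d_j$ is the number of zeros of $x_j(\vp_0)$. The line bundle attached to $\alpha_j$ has degree $d_j-(2g-2)<0$. So the associated chains of line bundles are stable Higgs bundles. The $\Sigma_d$ are thus components of the $\C^*$-fixed locus in the smooth part of the moduli space. Their attracting sets $S_d$ are affine bundles over them, of codimension $\ind$.

Take the union over the two topological types. By Proposition \ref{index} and Lemma \ref{central}, the complement of $\cU\cup\bigcup_d S_d$ has dimension at most $d_G-g+b$. Let $\cM'$ be the complement of its closure. By Lemmas \ref{remove} and \ref{nah}, in degrees less than $g-b$ the equivariant cohomology of $\Hom(\pi_1X,G)$ is the cohomology of the smooth stack $\cM'$.

Ordered by the value of the Hitchin function on the fixed locus, the strata $\cU\cap\cM'$ and $S_d\cap\cM'$ filter $\cM'$ by open substacks. In our range of degrees, the terms of the Gysin sequences are two copies of the cohomology of the stack of $L$-bundles of a given type, and the groups $H^{i-2\ind}(\Sigma_d)(-\ind)$. All of these are pure of weight equal to the total degree $i$; for the stack of bundles this holds because its cohomology is generated by the Atiyah--Bott classes. So the connecting maps vanish.

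By Macdonald's formula \cite{Mac}, the Poincar\'e series in this range is
$$2A_H(t)+\prod_{j=1}^m\sum_{d\ge0}t^{(4j-2)d}P_t(\Sym^dX)
=2A_H(t)+\prod_{j=1}^m\frac{(1+t^{4j-1})^{2g}}{(1-t^{4j-2})(1-t^{4j})}.$$
The basic invariants of $\mathrm{SO}(2m+1)$ have degrees $2,4,\dots,2m$, so the last product is $A_H(t)$.
\end{proof}

In this sum the term $d=0$ is the Hitchin component, and $\Sigma_d$ has second Stiefel--Whitney class $\sum_j jd_j$ modulo $2$. For the other non-Hermitian groups with a magical triple, Proposition \ref{index} still locates the strata of small codimension, but we have not computed their contribution.

\end{document}
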